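\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3.2cm,vmargin=3.5cm]{geometry}
\usepackage{amsfonts,amssymb,mathrsfs,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\N{\mathbb{N}}
\newcommand\B{\mathbb{B}}
\newcommand\Oc{\mathcal{O}}
\newcommand\Aut{\mathrm{Aut}}
\newcommand\wt{\widetilde}

\begin{document}

\begin{center}
{\bf\LARGE Proper holomorphic immersions and embeddings\\[1mm] in low codimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{5mm}

\begin{quote}
{\small
\noindent{\bf Abstract}\hspace*{0.1cm}
We show that every holomorphic immersion of a Stein manifold $X$ into $\C^N$ with $N>\dim X$ is a locally uniform limit of proper holomorphic immersions (Theorem \ref{th:main}). Consequently, every Stein manifold of dimension $n\ge2$ immerses properly into $\C^{[3n/2]}$ (Corollary \ref{cor:optimal}). This dimension is the best possible, and the result closes the gap left for odd $n$ by the work of Eliashberg, Gromov, and Sch\"urmann. It also follows that every domain of holomorphy in $\C^n$ immerses properly into $\C^{n+1}$. By a related construction, we embed the ball and the polydisc of $\C^n$ as closed complex submanifolds of $\C^{n+2}$ (Theorem \ref{th:ball}).

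\vspace*{0.1cm}
\noindent{\bf Keywords}\hspace*{0.1cm} Stein manifold, proper holomorphic immersion, holomorphic embedding.

\vspace*{0.1cm}
\noindent{\bf MSC (2020):}\hspace*{0.1cm} 32Q40; 32E10, 32E30, 32H35, 32M17.}
\end{quote}

\section{Introduction}\label{sec:intro}

One of the classical questions about Stein manifolds asks for the smallest Euclidean space into which they can be properly holomorphically immersed or embedded. (See \cite[Chapter 9]{Fbook} and \cite{Fsurvey} for its history.) Here we answer this question for immersions, by showing that properness costs no additional dimension once the codimension is positive. We also lower the embedding codimension of the ball and the polydisc to two.

Let $X$ be a Stein manifold of dimension $n$; all manifolds are assumed connected. By the theorems of Remmert, Narasimhan \cite{Narasimhan}, and Bishop \cite{Bishop}, $X$ immerses properly into $\C^{2n}$ and embeds properly into $\C^{2n+1}$. Eliashberg and Gromov \cite{EG} and Sch\"urmann \cite{Schurmann} reduced these dimensions, for $n\ge2$, to
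\[
 \Big[\frac{3n+1}2\Big]\quad\text{for proper immersions},\qquad
 \Big[\frac{3n}2\Big]+1\quad\text{for proper embeddings}.
\]
Forster \cite{Forster} had found, for each $n\ge 2$, a Stein $n$-manifold which does not embed properly into $\C^{[3n/2]}$ and does not immerse into $\C^{[3n/2]-1}$. Thus the embedding dimension is optimal, and so is the immersion dimension for even $n$. For odd $n$, two values of the latter remained possible; see \cite[Section 9.3]{Fbook} and \cite{Fsurvey}.

Much more is known if properness is not required. A {\em formal immersion} of $X$ into $\C^N$ is a continuous, fibrewise injective, complex vector bundle map $TX\to X\times\C^N$. Gromov and Eliashberg \cite{GE,Gromov} proved that for $N>n$ the existence of a formal immersion implies that of a holomorphic one, but their immersions need not be proper. The main theorem of this paper removes the difference between the two problems.

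\begin{theorem}\label{th:main}
Let $X$ be a Stein manifold and $N>\dim X$. Every holomorphic immersion $X\to\C^N$ can be approximated, uniformly on compact sets, by proper holomorphic immersions $X\to\C^N$. In particular, $X$ admits a proper holomorphic immersion into $\C^N$ if and only if it admits a formal immersion into $\C^N$.
\end{theorem}

The assumption on $N$ is necessary. A proper immersion of an $n$-manifold into $\C^n$ is a covering map, so it exists only if the manifold is $\C^n$ itself.

\begin{corollary}\label{cor:optimal}
For every $n\ge2$, the smallest $N$ such that all Stein manifolds of dimension $n$ admit a proper holomorphic immersion into $\C^N$ is $N=[3n/2]$.
\end{corollary}

\begin{proof}
Formal immersions are the sections of a bundle whose fibre, the space of injective linear maps $\C^n\to\C^N$, is $2(N-n)$-connected. A Stein $n$-manifold has the homotopy type of a CW complex of dimension at most $n$, so a section exists when $n\le 2(N-n)+1$. This holds for $N=[3n/2]>n$, and Theorem \ref{th:main} applies. Forster's examples give the lower bound.
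\end{proof}

For individual manifolds the gain can be much larger.

\begin{corollary}\label{cor:parallel}
Every Stein manifold of dimension $n$ with trivial tangent bundle admits a proper holomorphic immersion into $\C^{n+1}$. This applies to all domains of holomorphy in $\C^n$ and to all contractible Stein manifolds.
\end{corollary}

Proper holomorphic {\em maps} in codimension one have long been available, both into Euclidean spaces \cite{Bishop} and into balls (Dor \cite{Dor}; see also \cite{DF}). However, general position turns them into immersions only when the target has dimension at least $2n$.

We now turn to embeddings. The disc embeds properly into $\C^2$ by a theorem of Kasahara and Nishino (see \cite{Fsurvey}), and Globevnik \cite{Globevnik} constructed, for each $n$, bounded domains in $\C^n$ which embed properly into $\C^{n+1}$. His domains arise from a limiting process and cannot be prescribed exactly. For the unit ball $\B^n$ and for the polydisc, we know of no earlier bound on the codimension that is independent of $n$.

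\begin{theorem}\label{th:ball}
Let $D\subset\C^n$ be the ball, the polydisc, or any Cartesian product of balls. Then $D$ admits a proper holomorphic embedding into $\C^{n+2}$.
\end{theorem}

This improves the bound $[3n/2]+1$ for all $n\ge4$. Unlike the results on immersions, it may miss the optimal dimension by one, and we do not settle the following questions.

\begin{problem}
Does $\B^n$ embed properly holomorphically into $\C^{n+1}$ for $n\ge2$? Does every domain of holomorphy in $\C^n$ embed properly holomorphically into $\C^{n+2}$?
\end{problem}

The proofs of both theorems resemble the boundary lifting scheme by which Alarc\'on, Drinovec Drnov\v sek, Forstneri\v c, and L\'opez \cite{ADFL} constructed proper minimal surfaces. One moves the boundary of a compact piece to a higher level of an exhaustion function of the target, and then repeats. The deformation oscillates rapidly, is negligible on a given compact set, and preserves the differential condition on the map. In \cite{ADFL} it comes from a Riemann--Hilbert problem. We use explicit terms $e^{dz}$ and $\zeta^m$ with large exponents, inserted into maps that are locally, respectively globally, biholomorphic.

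Theorem \ref{th:main} is proved in Section \ref{sec:immersions}. We cover the boundary of a domain in $X$ by $n+1$ compact sets, each holomorphically separated from the set of approximation, and we make the real part of one component of the immersion large on each of them. We then compose with a locally biholomorphic map of $\C^N$, after which $N-1$ components suffice to lift a boundary (Proposition \ref{prop:lifting}). This is a version, for immersions, of Bishop's reduction of analytic polyhedra \cite{Bishop}. In the limit, these $N-1$ components form an almost proper map. As in \cite{Bishop,Narasimhan}, the last component is then used to achieve properness. Single components are modified by the technique of Gromov and Eliashberg \cite{GE,Gromov}, in the form with approximation due to Kolari\v c \cite{Kolaric}.

Theorem \ref{th:ball} is proved in Section \ref{sec:ball}, where boundaries are lifted by automorphisms of $\C^{n+1}$. For the polydisc, shears like those in \cite{Globevnik} suffice. For the ball, we first pass to a polydisc by maps built from the multiplication of polynomials, handling one variable at a time. Almost proper embeddings of curves in $\C^2$ were studied by Alarc\'on and Forstneri\v c \cite{AF}.

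\section{Almost proper maps and approximation of immersions}\label{sec:prelim}

Throughout, $X$ is a Stein manifold of dimension $n$. We write $|z|=\max_j|z_j|$ and denote the Euclidean norm by $\|z\|$. The boundary and the interior of a set $A$ are $bA$ and $\mathring A$, and ``near $A$'' means ``on a neighborhood of $A$''. A compact $\Oc(X)$-convex set has a basis of Stein neighborhoods and a basis of compact $\Oc(X)$-convex neighborhoods. We use Cartan's Theorems A and B and the Oka--Weil theorem freely.

\subsection{Two known theorems}

A holomorphic map $X\to\C^m$ is {\em almost proper} if the preimage of each compact set has compact connected components. Its fibres are then discrete, since compact analytic subsets of $X$ are finite.

\begin{theorem}[Bishop \cite{Bishop}; see {\cite[Section VII.C]{GR}}]\label{th:Bishop}
Almost proper maps $X\to\C^n$ are dense in $\Oc(X)^n$.
\end{theorem}

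Hence, if $m\ge n$, every holomorphic map to $\C^m$ defined near a compact $\Oc(X)$-convex set $L$ can be approximated, uniformly near $L$, by holomorphic maps $X\to\C^m$ with discrete fibres.

\begin{theorem}[Gromov and Eliashberg \cite{GE}, {\cite[Section 2.1.5]{Gromov}}; Kolari\v c \cite{Kolaric}]\label{th:GE}
Let $N>n$, let $L\subset X$ be a compact $\Oc(X)$-convex set, possibly empty, and let $F$ be a holomorphic immersion into $\C^N$ defined near $L$. If some formal immersion of $X$ into $\C^N$ agrees with $dF$ near $L$, then there are holomorphic immersions $X\to\C^N$ approximating $F$ uniformly on $L$.
\end{theorem}

It suffices that $dF$ be homotopic near $L$, through formal immersions, to the restriction of a formal immersion of $X$. To see this, insert a cut-off function into the parameter of the homotopy.

\subsection{From almost proper maps to proper maps}

The next lemma isolates a classical argument from \cite{Bishop,Narasimhan}.

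\begin{lemma}\label{lem:exhaust}
Let $U_1\Subset U_2\Subset\cdots$ be open sets with union $X$, and let $g\colon X\to\C^m$ be a holomorphic map with $|g|>j$ on $bU_j$ for all $j$. Set
\[
 G_j=\{x\in U_j:|g(x)|\le j\},\qquad H_j=\{x\in U_{j+1}\setminus U_j:|g(x)|\le j\}.
\]
Then $g$ is almost proper, and the following hold.
\begin{itemize}
\item[\rm(a)] $G_j$ and $H_j$ are disjoint compact subsets of $\mathring G_{j+1}$, and $\bigcup_jG_j=X$.
\item[\rm(b)] $G_j$ and $G_j\cup H_j$ are $\Oc(X)$-convex.
\item[\rm(c)] If $h\in\Oc(X)$ satisfies $|h|>j$ on $H_j$ for all large $j$, then $(g,h)$ is proper.
\end{itemize}
\end{lemma}

\begin{proof}
The set $S=\{|g|\le j\}$ misses $bU_k$ for all $k\ge j$. This gives almost properness and (a). Let $E$ be either set in (b). It is compact and relatively open in $S$, and its hull $\widehat E$ lies in $S$. So $\widehat E\setminus E$ is compact. Applying the Oka--Weil theorem to the function equal to $0$ near $E$ and to $1$ near $\widehat E\setminus E$, we see that $\widehat E=E$. In (c), we have $|(g,h)|>j$ on $U_{j+1}\setminus U_j$ for all large $j$.
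\end{proof}

\subsection{Changing one component of an immersion}

Let $(g,h_0)\colon\Omega\to\C^{N-1}\times\C$ be a holomorphic immersion of an open set $\Omega\subset X$. Consider the analytic set
\[
 \Sigma=\{x\in\Omega:\ker dg_x\ne0\}.
\]
For $x\in\Sigma$, the kernel of $dg_x$ is a line on which $dh_0$ does not vanish. If $h$ is holomorphic on an open set $V\subset\Omega$, restriction to these lines defines a function $dh/dh_0$ on $\Sigma\cap V$.

\begin{definition}
The function $h$ is {\em compatible} with $(g,h_0)$ if $dh/dh_0=e^{\lambda}$ for some continuous function $\lambda$ on $\Sigma\cap V$.
\end{definition}

In this case $(g,h)$ is an immersion on $V$. Moreover, if we extend $\lambda$ continuously to $V$, then
\begin{equation}\label{eq:homotopy}
 \big(dg,\ e^{t\lambda}dh_0+t(dh-e^\lambda dh_0)\big),\qquad t\in[0,1],
\end{equation}
is a homotopy of formal immersions from $d(g,h_0)$ to $d(g,h)$. Indeed, its last component equals $e^{t\lambda}dh_0$ on $\ker dg$.

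The idea of the following lemma comes from \cite{Gromov,Kolaric}. We prove the version that we need.

\begin{lemma}\label{lem:Runge}
Let $K\subset L$ be compact $\Oc(X)$-convex sets, and let $(g,h_0)$ be a holomorphic immersion near $L$ such that $g$ has discrete fibres. Then every compatible function $h$ defined near $K$ can be approximated, uniformly on $K$, by compatible functions defined near $L$.
\end{lemma}

\begin{proof}
We work on a Stein neighborhood $\Omega$ of $L$, which we shrink as needed. The bundle map $d(g,h_0)$ has a holomorphic left inverse on $\Omega$. Let $\xi$ be the vector field obtained by applying this inverse to $(0,\ldots,0,1)$. Then $v=dh_0(v)\,\xi(x)$ for all $v\in\ker dg_x$. Thus $\xi$ spans $\ker dg$ along $\Sigma$, and $dh/dh_0=\xi h$ there.

Let $s_1,\ldots,s_m\in\Oc(\Omega)$ generate the ideal sheaf of $\Sigma$. The functions $\xi^rs_l$ $(r\ge0,\ 1\le l\le m)$ have no common zero. Otherwise, the integral curve of $\xi$ through such a point would be a nonconstant curve in $\Sigma$ on which $g$ is constant. After shrinking $\Omega$, finitely many of these functions have no common zero, so there is a finite sum
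\begin{equation}\label{eq:one}
 \sum_{r,l}(\xi^rs_l)\,b_{r,l}=1,\qquad b_{r,l}\in\Oc(\Omega).
\end{equation}
In the ring of holomorphic linear differential operators on $\Omega$, consider the right ideal generated by $\xi$ and by the multiplication operators $s_1,\ldots,s_m$. If it contains a function $a$, then it also contains the function $\xi a=\xi\circ a-a\circ\xi$. By \eqref{eq:one} it contains $1$. Hence there are holomorphic differential operators $P,Q_1,\ldots,Q_m$ with $\xi\circ P+\sum_ls_lQ_l=\mathrm{Id}$. In particular,
\begin{equation}\label{eq:P}
 \xi(Pb)=b\quad\text{on $\Sigma$ for every $b\in\Oc(\Omega)$}.
\end{equation}

Let $V\subset\Omega$ be a Stein neighborhood of $K$ on which $h$ is compatible. A continuous logarithm of $\xi h$ on $\Sigma\cap V$ is locally the restriction of a holomorphic branch of $\log\xi h$, so it extends to some $\lambda\in\Oc(V)$. Then
\[
 \xi h-e^\lambda=\sum_ls_lc_l\quad\text{with } c_l\in\Oc(V).
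\]
Approximate $h,\lambda,c_l$, on a compact $\Oc(X)$-convex neighborhood of $K$ in $V$, by functions $h',\lambda',c'_l\in\Oc(X)$. Put
\[
 b=\xi h'-e^{\lambda'}-\sum_ls_lc_l',\qquad \wt h=h'-Pb.
\]
Both are holomorphic on $\Omega$. By \eqref{eq:P} we have $\xi\wt h=e^{\lambda'}$ on $\Sigma$, so $\wt h$ is compatible. Since $P$ is a fixed differential operator, the Cauchy estimates show that $Pb$ is as small as we wish on $K$ when the approximations are close enough.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:immersions}

We first find a boundary which can be covered by few holomorphically convex pieces.

\begin{lemma}\label{lem:cover}
For every compact set $K\subset X$ there are an open set $W$, a compact $\Oc(X)$-convex set $L$, and compact sets $K_i,A_i\subset L$ for $i=1,\ldots,n+1$, such that
\begin{itemize}
\item[\rm(a)] $K\subset W\Subset\mathring L$ and $bW\subset A_1\cup\cdots\cup A_{n+1}$;
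\item[\rm(b)] $K\subset K_i$, $K_i\cap A_i=\emptyset$, and $K_i\cup A_i$ is $\Oc(X)$-convex for every $i$.
\end{itemize}
\end{lemma}

\begin{proof}
Take an almost proper map $u=(u_1,\ldots,u_n)\colon X\to\C^n$, scaled so that $|u|<1$ on $K$. The locally compact space $\{|u|\le1\}$ has compact components, so it has a compact relatively open subset containing $K$. Hence there is an open set $W$ with $K\subset W\Subset X$ and $|u|>1$ on $bW$. Choose a compact $\Oc(X)$-convex set $L$ with $\overline W\subset\mathring L$.

Put $c=1/(2\sqrt n)$. Replace $u_1,\ldots,u_n$ by high powers of themselves and then set $u_{n+1}=u_1^2+\cdots+u_n^2$, so that $|u_i|\le c/2$ on $K$ for $i=1,\ldots,n+1$. Define
\[
 K_i=\{x\in L:|u_i(x)|\le c/2\},\qquad A_i=\{x\in L:|\Re u_i(x)|\ge c\}.
\]
At a point of $bW$ outside $A_1\cup\cdots\cup A_n$ we have
\[
 \Re u_{n+1}=2\sum_{i=1}^n(\Re u_i)^2-\sum_{i=1}^n|u_i|^2<2nc^2-1=-\frac12\le-c.
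\]
This proves (a). The set $K_i\cup A_i$ is the preimage in $L$, under $u_i$, of a union of three disjoint compact convex subsets of $\C$. Such a union is polynomially convex, which proves (b).
\end{proof}

The following proposition is the inductive step. It is essential that only $N-1$ components occur in its conclusion, since the last one will be needed for properness.

\begin{proposition}[Lifting a boundary with $N-1$ components]\label{prop:lifting}
Let $F\colon X\to\C^N$ be a holomorphic immersion with $N>n$, let $K\subset X$ be compact, and let $\epsilon,R>0$. Then there are a holomorphic immersion $\wt F=(\wt g,\wt h)\colon X\to\C^{N-1}\times\C$ and an open set $U$ with $K\subset U\Subset X$ such that
\[
 |\wt F-F|<\epsilon\ \text{ on } K\qquad\text{and}\qquad|\wt g|>R\ \text{ on } bU.
\]
\end{proposition}

\begin{proof}
We may assume that $K$ is $\Oc(X)$-convex. Write $F=(f_1,\ldots,f_N)$. After translating $F$ and increasing $R$, we may also assume that
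\begin{equation}\label{eq:onK}
 \Re f_i<-1\quad(i=1,\ldots,N)\qquad\text{and}\qquad|F|<R\quad\text{on }K.
\end{equation}
Let $W,L,K_i,A_i$ be given by Lemma \ref{lem:cover}. We shall replace $F$ finitely many times by immersions defined near $L$. Each change will be arbitrarily small on $K$, so \eqref{eq:onK} persists, and it will preserve the homotopy class of $dF$ near $L$.

\smallskip
\noindent{\em Step 1: Raising the real parts.}
For $i=1,\ldots,n+1$ in turn, do the following; recall that $n+1\le N$. Using Theorem \ref{th:Bishop}, perturb the $N-1$ components other than $f_i$ slightly near $L$, so that the map which they form has discrete fibres and $F$ is still an immersion. Regard $f_i$ as the last component. For any constant $C$, the function equal to $f_i$ near $K_i$ and to $f_i+C$ near $A_i$ is compatible with $F$. Taking $C>0$ large and applying Lemma \ref{lem:Runge} to $K_i\cup A_i\subset L$, we replace $f_i$ by a compatible function which is close to it on $K$ and has real part greater than $2$ on $A_i$.

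The homotopy class of $dF$ is preserved by \eqref{eq:homotopy}. The inequalities obtained for earlier indices persist if the perturbations are small enough. Hence we arrive at
\begin{equation}\label{eq:mu}
 \mu:=\max_{1\le i\le N}\Re f_i>2\quad\text{on }bW.
\end{equation}
By one more small perturbation we arrange that the map
\[
 \delta=(f_2-f_1,\ldots,f_N-f_1)
\]
has discrete fibres. We now fix this $F$.

\smallskip
\noindent{\em Step 2: Reduction to $N-1$ components.}
For $d\in\N$ define $B_d\colon\C^N\to\C^{N-1}$ by
\begin{equation}\label{eq:B}
 B_d(z)=\big(z_i+e^{dz_{i+1}}-e^{dz_1}\big)_{i=1}^{N-1}.
\end{equation}
Put $g_d=B_d\circ F$ and $Z_d=\{x\in\overline W:|g_d(x)|\le R\}$. By \eqref{eq:onK}, $g_d$ tends to $(f_1,\ldots,f_{N-1})$ uniformly on $K$, and $K\subset Z_d$ for large $d$.

We claim that, for all large $d$, no connected component of $Z_d$ meets both $K$ and $bW$. Suppose this fails for infinitely many $d$. For each of them there is a path from $K$ to $bW$ in the open set $\{x\in\mathring L:|g_d(x)|<R+1\}$. By \eqref{eq:onK} and \eqref{eq:mu}, it has a subpath $\gamma_d$ in $\{\mu\ge1\}$ joining $\{\mu=1\}$ to $\{\mu>2\}$. With $C=R+1+\max_L|F|$, we have on $\gamma_d$
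\[
 |e^{df_i}-e^{df_1}|\le C\quad(i=2,\ldots,N),\qquad \max_i|e^{df_i}|\ge e^d.
\]
(In exponents, $df_i$ is the product of the integer $d$ and the function $f_i$.) It follows that $|e^{df_1}|\ge e^d-C$, and so $|e^{d(f_i-f_1)}-1|<1/2$ on $\gamma_d$ when $d$ is large. The components of $\{w\in\C:|e^w-1|<1/2\}$ have diameter less than $4$. Hence $f_i-f_1$ varies by at most $4/d$ along $\gamma_d$.

A subsequence of the sets $\gamma_d$ converges in the Hausdorff metric to a compact connected subset of $L$. The map $\delta$ is constant on this set, and the set meets both $\{\mu=1\}$ and $\{\mu\ge2\}$. This is impossible since $\delta$ has discrete fibres, and the claim follows.

For large $d$, the compact set $Z_d$ is therefore the union of two disjoint compact sets $Z'\supset K$ and $Z''\supset Z_d\cap bW$. Choose an open set $U$ with $Z'\subset U\Subset W\setminus Z''$. Then
\begin{equation}\label{eq:large}
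 |g_d|>R\quad\text{on }bU.
\end{equation}

\smallskip
\noindent{\em Step 3: Restoring the last component.}
The Jacobian matrix of $B_d$ with respect to $z_2,\ldots,z_N$ is triangular, and its diagonal entries vanish nowhere. Hence $(B_d,z_1)$ is locally biholomorphic on all of $\C^N$, and $(g_d,f_1)$ is an immersion near $L$. Its differential is homotopic to $dF$, because every continuous map $\C^N\to GL_N(\C)$ is homotopic to the constant map $I$. It remains to replace $f_1$ by a compatible function close to $f_N$ on $K$.

On the convex set $Q=\{z\in\C^N:\Re z_i<-1\text{ for all }i\}$, the maps $(B_d,z_N)$ tend to the identity uniformly together with their first derivatives. Fix $d$ so large that Step 2 applies, $g_d$ is close to $(f_1,\ldots,f_{N-1})$ on $K$, and $(B_d,z_N)$ is locally biholomorphic on $Q$. Let $v$ be the holomorphic vector field on $\C^N$ determined by $dB_d(v)=0$ and $dz_1(v)=1$. Then $dz_N(v)$ has no zeros in $Q$, so it equals $e^\alpha$ for some $\alpha\in\Oc(Q)$.

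Choose a compact neighborhood $K'\subset L$ of $K$ with $F(K')\subset Q$. If $x\in K'$ and $0\ne\tau\in\ker(dg_d)_x$, then $dF(\tau)$ is a nonzero multiple of $v(F(x))$. Therefore
\[
 df_1(\tau)\ne0\qquad\text{and}\qquad df_N(\tau)=e^{\alpha(F(x))}df_1(\tau).
\]
In particular, $dg_d$ does not vanish on the compact set of unit tangent vectors over $K'$ which violate the inequality
\begin{equation}\label{eq:cone}
 \big|e^{-\alpha\circ F}df_N(\tau)-df_1(\tau)\big|<\tfrac12|df_1(\tau)|.
\end{equation}

Approximate $g_d$ near $L$ by a map $g$ with discrete fibres. If the approximation is close enough, then $(g,f_1)$ is an immersion near $L$ in the same homotopy class, $|g|>R$ on $bU$, and \eqref{eq:cone} holds for all nonzero $\tau\in\ker dg$ over $K'$. By the last property, $f_N$ is compatible with $(g,f_1)$ on $\mathring K'$. Lemma \ref{lem:Runge} now gives a compatible function $h$ near $L$ which is close to $f_N$ on $K$.

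The immersion $(g,h)$ is close to the original map on $K$. By \eqref{eq:homotopy}, its differential is homotopic near $L$ to that of the original map, which is defined on all of $X$. Theorem \ref{th:GE} lets us approximate $(g,h)$ on $L\supset\overline U$ by a holomorphic immersion $\wt F\colon X\to\C^N$, and $\wt F$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $F_0\colon X\to\C^N$ be a holomorphic immersion, $K\subset X$ a compact set, and $\epsilon_0>0$. Choose an open set $U_0$ with $K\subset U_0\Subset X$ and compact sets $E_j$ with union $X$. By Proposition \ref{prop:lifting} we find, for $j=1,2,\ldots$, holomorphic immersions $F_j\colon X\to\C^N$, open sets $U_j$, and numbers $0<\epsilon_j<\epsilon_{j-1}/2$ such that
\begin{itemize}
\item[\rm(i$_j$)] $\overline U_{j-1}\cup E_j\subset U_j\Subset X$;
\item[\rm(ii$_j$)] $|F_j-F_{j-1}|<\epsilon_{j-1}/2$ on $\overline U_{j-1}$;
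\item[\rm(iii$_j$)] every holomorphic map $(g,h)\colon X\to\C^{N-1}\times\C$ within $\epsilon_j$ of $F_j$ on $\overline U_j$ is an immersion on $\overline U_{j-1}$ and satisfies $|g|>j$ on $bU_j$.
\end{itemize}
The sequence converges to a holomorphic map $(g,h_0)$ which is within $\epsilon_j$ of $F_j$ on $\overline U_j$ for every $j\ge0$. Thus $(g,h_0)$ is an immersion, and Lemma \ref{lem:exhaust} applies to $g$. In particular, $g$ has discrete fibres. Let $G_j$ and $H_j$ be the sets in that lemma, and fix $k\ge1$ with $K\subset G_k$.

We now construct, for $j\ge k$, functions $h_j$ which are defined near $G_j$ and compatible with $(g,h_0)$, together with numbers $\eta_j>0$. Begin with $h_k=h_0$ and $\eta_k=\epsilon_0$. Given $h_j$ and $\eta_j$, apply Lemma \ref{lem:Runge} to the pair $G_j\cup H_j\subset G_{j+1}$ and to the function equal to $h_j$ near $G_j$ and to $h_0+C$ near $H_j$, where $C$ is a large constant. We obtain $h_{j+1}$ with
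\[
 |h_{j+1}-h_j|<\eta_j/2\ \text{ on }G_j,\qquad|h_{j+1}|>j\ \text{ on }H_j.
\]
Choose $0<\eta_{j+1}<\eta_j/2$ so small that, for every $h\in\Oc(X)$ within $\eta_{j+1}$ of $h_{j+1}$ on $G_{j+1}$, the map $(g,h)$ is an immersion on $G_j$ and $|h|>j$ on $H_j$.

The limit $h=\lim_jh_j\in\Oc(X)$ has these two properties for all $j\ge k$. By Lemma \ref{lem:exhaust}\,(c), $(g,h)$ is a proper holomorphic immersion, and it is within $2\epsilon_0$ of $F_0$ on $K$. The last statement of the theorem follows from Theorem \ref{th:GE} with $L=\emptyset$.
\end{proof}

\section{Liftable maps and the proof of Theorem \ref{th:ball}}\label{sec:ball}

The deformations in Section \ref{sec:immersions} may create double points. To keep the maps injective, we now work with restrictions of holomorphic automorphisms of $\C^{n+1}$ to the hyperplane $\C^n\times\{0\}$. The estimates are simplest for their degenerate limits, so we study those first.

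\subsection{Liftable maps and admissible sets}

\begin{definition}
A holomorphic map $T\colon\C^n\to\C^n$ is {\em liftable} if $z\mapsto(T(z),0)$ is a locally uniform limit of maps $z\mapsto\Phi(z,0)$ with $\Phi\in\Aut(\C^{n+1})$.
\end{definition}

\begin{lemma}\label{lem:liftable}
Automorphisms of $\C^n$ and compositions of liftable maps are liftable. So are the following maps:
\begin{itemize}
\item[\rm(a)] a map which replaces one coordinate by an arbitrary entire function on $\C^n$;
\item[\rm(b)] a map of $\C^k\times\C\times\C^{n-k-1}$ to $\C^{k+1}\times\C^{n-k-1}$ of the form
\[
 (q,\zeta,u)\mapsto\big(M(\zeta)q+v(\zeta),\,u\big),
\]
where $M$ is a polynomial $(k+1)\times k$ matrix of rank $k$ at every point, and $v\colon\C\to\C^{k+1}$ is polynomial.
\end{itemize}
\end{lemma}

\begin{proof}
The statement on automorphisms is clear. To approximate $T'\circ T$ on a compact set $K$, first choose an automorphism $\Phi'$ for $T'$ on $T(K)$, and then an automorphism $\Phi$ for $T$ on $K$ with a sufficiently small error. Then $\Phi'\circ\Phi$ gives the approximation.

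For (a), with $z=(z',z_n)$ and $f\in\Oc(\C^n)$, let $\epsilon\to0$ in the automorphisms
\[
 (z,s)\mapsto(z',\,f(z)+s,\,\epsilon z_n).
\]
In (b), the maximal minors of $M$ have no common zero, so there is a polynomial column $e(\zeta)$ with $\det(M,e)=1$. Let $\epsilon\to0$ in the automorphisms
\[
 (q,\zeta,u,s)\mapsto\big(M(\zeta)q+s\,e(\zeta)+v(\zeta),\,u,\,\epsilon\zeta\big).\qedhere
\]
\end{proof}

\begin{definition}
A compact set $C\subset\C^n$ is {\em admissible} if for every neighborhood $\Omega$ of $C$ there are an open set $U$ with $C\subset U\Subset\Omega$ and a liftable map $T$ such that
\begin{equation}\label{eq:admissible}
 |T|<1\ \text{ on }C,\qquad|T|>1\ \text{ on }bU.
\end{equation}
\end{definition}

Closed polydiscs are admissible, and so are images of admissible sets under automorphisms. If $T$ is liftable, then so is $T\times\mathrm{Id}$. Hence Cartesian products of liftable maps are liftable, and Cartesian products of admissible sets are admissible.

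\begin{lemma}\label{lem:pullback}
Let $C$ be a compact subset of a bounded open set $V\subset\C^n$. Assume that there are a liftable map $S$ and an admissible set $C'$ with $S(C)\subset C'$ and $S(bV)\cap C'=\emptyset$. Then \eqref{eq:admissible} holds for some liftable map $T$ and some open set $U$ with $C\subset U\subset V$.
\end{lemma}

\begin{proof}
Choose $T'$ and $U'$ as in \eqref{eq:admissible} for $C'$, with $\overline{U'}\cap S(bV)=\emptyset$. Put $U=V\cap S^{-1}(U')$. Then $S(bU)\subset bU'$, and we take $T=T'\circ S$.
\end{proof}

\subsection{Admissibility of the ball}

Consider a continuous function on $\C$ of the form
\begin{equation}\label{eq:phi}
 \varphi(\zeta)=\max_{0\le l\le\nu}\big(a_l+b_l\log|\zeta|\big),
\end{equation}
where $\nu\ge1$, the $a_l$ are real, and $0=b_0<b_1<\cdots<b_\nu$ are rational. The term with $l=0$ is the constant $a_0$. We assume that each term is the strict maximum somewhere, and that the last one is the strict maximum for $|\zeta|\ge1$.

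\begin{lemma}\label{lem:matrix}
Given $\varphi$ as above and $k\in\N$, there is a constant $c\ge1$ with the following property. For every large $p\in\N$ such that all $pb_l$ are integers, there is a polynomial $(k+1)\times k$ matrix $M$ with
\begin{equation}\label{eq:M}
 c^{-1}e^{p\varphi(\zeta)}|q|\le|M(\zeta)q|\le c\,e^{p\varphi(\zeta)}|q|,\qquad\zeta\in\C,\ q\in\C^k.
\end{equation}
For $|\zeta|\ge1$, the lower bound already holds for the first $k$ components of $M(\zeta)q$.
\end{lemma}

\begin{proof}
Let $P_0$ be the sum of the monomials $e^{pa_l}\zeta^{pb_l}$ with $l\equiv\nu\pmod2$, and let $P_1$ be the sum of the others.

In the variable $\log|\zeta|$, the terms in \eqref{eq:phi} are affine functions with distinct slopes. They are maximal on consecutive closed intervals with nonempty interiors. Hence there is a $\kappa>0$ such that, wherever the $l$th term is maximal, the terms with indices $l'$ satisfying $|l'-l|\ge2$ are at most $\varphi-\kappa$. We may also assume that, for $|\zeta|\ge1$, all terms but the last are at most $\varphi-\kappa$. For large $p$ it follows that
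\[
 \tfrac12e^{p\varphi}\le\max\{|P_0|,|P_1|\}\le(\nu+1)e^{p\varphi}\ \text{ on }\C,\qquad |P_1|\le|P_0|\ \text{ for }|\zeta|\ge1.
\]

Let $M(\zeta)q$ be the vector of coefficients, in increasing order of degree, of the polynomial
\[
 \big(P_0(\zeta)+P_1(\zeta)Y\big)\big(q_1+q_2Y+\cdots+q_kY^{k-1}\big)
\]
in the variable $Y$. A product of nonzero polynomials is nonzero. By homogeneity and compactness, $|Mq|$ is therefore comparable to $\max\{|P_0|,|P_1|\}\,|q|$, with constants depending only on $k$. This gives \eqref{eq:M}. The first $k$ rows of $M$ form a triangular matrix with $P_0$ on the diagonal. So the same argument, restricted to $|P_1|\le|P_0|$, gives the last statement.
\end{proof}

For $1\le k\le n$, $\lambda\in\N$, and $a>0$, define the compact set
\[
 C_k(\lambda,a)=\Big\{z\in\C^n:\ |z_j|\le1\ \text{for }j>k,\quad\max_{i\le k}|z_i|\le a\exp\Big(-\lambda\sum_{j>k}\varphi(z_j)\Big)\Big\}.
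\]

\begin{lemma}\label{lem:Hartogs}
All the sets $C_k(\lambda,a)$ are admissible.
\end{lemma}

\begin{proof}
For $k=n$ they are polydiscs. We use descending induction on $k$. Let $k<n$; by a linear change of coordinates it suffices to treat $C=C_k(\lambda,1)$. Write $z=(q,\zeta,u)\in\C^k\times\C\times\C^{n-k-1}$ and $\psi(u)=\lambda\sum_j\varphi(u_j)$. Given a neighborhood $\Omega$ of $C$, choose $\sigma>1$ so close to $1$ that
\[
 V=\big\{|\zeta|<\sigma,\ \ |u|<\sigma,\ \ |q|<\sigma e^{-\lambda\varphi(\zeta)-\psi(u)}\big\}\Subset\Omega.
\]
Let $c$ be the constant in Lemma \ref{lem:matrix}. Choose $d\in\N$ with $\sigma^d>3c^2$ such that the lemma provides a matrix $M$ for $p=d\lambda$. Fix $r\in(1,\sigma)$. With $q^d=(q_1^d,\ldots,q_k^d)$ and $m\in\N$, set
\[
 S(q,\zeta,u)=\Big(M(\zeta)q^d+\big(0,\ldots,0,(\zeta/r)^m\big),\ u\Big).
\]
This map is liftable by Lemma \ref{lem:liftable}, and $C'=C_{k+1}(d\lambda,2c)$ is admissible by the inductive hypothesis. Take $m$ so large that
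\begin{equation}\label{eq:m}
 |\zeta/r|^m<c\,e^{-d\psi(u)}\quad\text{for }|\zeta|\le1,\ |u|\le1.
\end{equation}
On $C$ we have $|M(\zeta)q^d|\le c\,e^{-d\psi(u)}$ by \eqref{eq:M}. Hence $S(C)\subset C'$.

We check that $S(q,\zeta,u)\notin C'$ for all $(q,\zeta,u)\in bV$ if $m$ is large. This is clear when $|u|>1$, so let $|u|\le1$. On the part of $bV$ where $|\zeta|=\sigma$, the $(k+1)$st component of $S$ tends to infinity uniformly as $m\to\infty$. At the remaining points we have $|q|=\sigma e^{-\lambda\varphi(\zeta)-\psi(u)}$, and hence
\[
 |M(\zeta)q^d|\ge c^{-1}\sigma^de^{-d\psi(u)}>3c\,e^{-d\psi(u)}.
\]
If $|\zeta|\ge1$, this estimate holds for the first $k$ components, which are not affected by the term $(\zeta/r)^m$. If $|\zeta|\le1$, that term is bounded by \eqref{eq:m}. In both cases one of the first $k+1$ components of $S$ has modulus greater than $2c\,e^{-d\psi(u)}$, as required. Lemma \ref{lem:pullback} completes the induction.
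\end{proof}

We reach the ball by the usual scaling at a strongly convex boundary point.

\begin{proposition}\label{prop:ball}
The closed unit ball of $\C^n$ is admissible.
\end{proposition}

\begin{proof}
We may assume that $n\ge2$. Let $H=\{(w,z)\in\C\times\C^{n-1}:\Re w>\|z\|^2\}$. We first show that each compact set $E\subset H$ lies in the interior of an admissible set $C'\subset H$.

Choose $\delta\in(0,1/n)$ and $\eta>0$ such that $(1-n\delta)(\Re w-\eta)>\|z\|^2$ on $E$. Put $\delta'=\delta(1-n\delta)$ and, for $t>0$,
\[
 G=\big\{(w,z):|z|\le1,\ |w|\le e^{-\delta\|z\|^2}\big\},\qquad A_t(w,z)=\Big(\eta+\frac{t^2}{\delta'}(1-w),\ tz\Big).
\]
On $G$ we have $\Re(1-w)\ge1-e^{-\delta\|z\|^2}\ge\delta'\|z\|^2$, so $A_t(G)\subset H$. For $(w,z)\in E$, the point $(w',z')=A_t^{-1}(w,z)$ satisfies $z'=z/t$ and
\[
 \log|w'|+\delta\|z'\|^2=-\frac{\delta}{t^2}\Big((1-n\delta)(\Re w-\eta)-\|z\|^2\Big)+O(t^{-4}),
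\]
uniformly on $E$. We can therefore fix $t$ so large that $E$ lies in the interior of $A_t(G)$.

The strictly convex function $s\mapsto\delta e^{2s}$ on $(-\infty,0]$ is uniformly approximated from below by the maximum of $0$ and finitely many of its tangent lines, taken at negative points and having rational slopes. Setting $s=\log|\zeta|$, we get a function $\varphi$ as in \eqref{eq:phi} which approximates $\delta|\zeta|^2$ from below on the closed unit disc. The corresponding set $C_1(1,1)$ contains $G$ and is as close to it as we wish. Hence we may take $C'=A_t(C_1(1,1))$, which is admissible by Lemma \ref{lem:Hartogs}.

Now let $K\subset\B^n$ be compact. The Cayley transform
\[
 \gamma(w,z)=\Big(\frac2{1+w}-1,\ \frac z{1+w}\Big)
\]
maps $\B^n$ biholomorphically onto $H$. Choose $C'$ as above for $E=\gamma(K)$, and choose a concentric ball $V\Subset\B^n$ containing $\gamma^{-1}(C')$. If $P$ is a Taylor polynomial of $1/(1+w)$ of high degree, then
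\[
 S(w,z)=\big(2P(w)-1,\ P(w)z\big)
\]
is so close to $\gamma$ on $\overline V$ that $S(K)\subset C'$ and $S(bV)\cap C'=\emptyset$. The map $S$ is a composition of maps of type (a) in Lemma \ref{lem:liftable}. By Lemma \ref{lem:pullback} there are a liftable map $T$ and an open set $U$ with $K\subset U\Subset\B^n$ such that $|T|<1$ on $K$ and $|T|>1$ on $bU$. Taking $K=\rho\overline{\B^n}$ with $\rho<1$ close to $1$, and dilating by $1/\rho$, we obtain the proposition.
\end{proof}

\subsection{Construction of the embedding}

Let $D\subset\C^n$ be a product of balls, which we take to be centred at the origin. By Proposition \ref{prop:ball}, the sets $\rho\overline D$ are admissible for all $\rho>0$. The next result plays the role of Proposition \ref{prop:lifting}.

\begin{proposition}[Lifting a boundary by automorphisms]\label{prop:lifting2}
Let $\Phi\in\Aut(\C^{n+1})$, let $K\subset D$ be compact, and let $\epsilon,R>0$. Then there are $\wt\Phi\in\Aut(\C^{n+1})$ and an open set $U$ with $K\subset U\Subset D$ such that
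\[
 |\wt\Phi-\Phi|<\epsilon\ \text{ on }K\times\{0\}\qquad\text{and}\qquad|\wt\Phi|>R\ \text{ on }bU\times\{0\}.
\]
\end{proposition}

\begin{proof}
Choose $\rho<1$ with $K\subset\rho\overline D$, and let $\pi\colon\C^{n+1}\to\C^n$ be the projection onto the first $n$ coordinates. Since $\rho\overline D$ is admissible, there are an open set $U$ with $K\subset U\Subset D$ and an automorphism $\Psi$ of $\C^{n+1}$ such that
\[
 |\pi\circ\Psi|<1\ \text{ on }K\times\{0\},\qquad|\pi\circ\Psi|>1\ \text{ on }bU\times\{0\}.
\]
Consider the triangular automorphisms
\[
 \Gamma_m(z_1,\ldots,z_{n+1})=(z_1,\ z_2+z_1^m,\ \ldots,\ z_{n+1}+z_n^m).
\]
As $m\to\infty$, they tend to the identity uniformly on $\Psi(K\times\{0\})$ and to infinity uniformly on $\Psi(bU\times\{0\})$. The fixed map $\Phi\circ\Psi^{-1}$ is a homeomorphism of $\C^{n+1}$. Hence $\wt\Phi=\Phi\circ\Psi^{-1}\circ\Gamma_m\circ\Psi$ has the required properties for large $m$.
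\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ball}]
Start with $F_0(z)=(z,0)$ and carry out the first recursion in the proof of Theorem \ref{th:main} on $X=D$, using Proposition \ref{prop:lifting2} in place of Proposition \ref{prop:lifting}. Each map $F_j$ has the form $\Phi_j(\cdot,0)$ with $\Phi_j\in\Aut(\C^{n+1})$, so it is an embedding. We can therefore replace (iii$_j$) by the following condition: every holomorphic map $g\colon D\to\C^{n+1}$ within $\epsilon_j$ of $F_j$ on $\overline U_j$ is an injective immersion on $\overline U_{j-1}$ and satisfies $|g|>j$ on $bU_j$. The limit is an injective holomorphic immersion $g\colon D\to\C^{n+1}$ to which Lemma \ref{lem:exhaust} applies.

Let $G_j$ and $H_j$ be the sets in that lemma. By the Oka--Weil theorem we choose $h_1,h_2,\ldots\in\Oc(D)$ successively so that
\[
 |h_j|<2^{-j}\ \text{ on }G_j,\qquad|h_1+\cdots+h_j|>j+1\ \text{ on }H_j.
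\]
Since $H_j\subset G_l$ for $l>j$, the sum $h=\sum_jh_j\in\Oc(D)$ satisfies $|h|>j$ on $H_j$ for every $j$. By Lemma \ref{lem:exhaust}\,(c), the injective holomorphic immersion $(g,h)\colon D\to\C^{n+2}$ is proper.
\end{proof}

\end{document}
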